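\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\LL}{\mathcal{L}_r^{\C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diver}{div}

\title[Isoperimetric inequalities for complex planes]{Isoperimetric inequalities for the measure of complex planes in complex hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}
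\subjclass{Primary 53C65; Secondary 52A40, 53C55, 31B15}
\keywords{Complex hyperbolic space, Crofton formulas, Isoperimetric inequalities, Capacity}

\begin{document}

\begin{abstract}
We show that, among compact sets of given volume in the complex hyperbolic space of dimension $n$, geodesic balls minimize the measure of the complex $r$-planes meeting the set, for every $r\le n/2$. For convex domains this gives sharp inequalities between hermitian intrinsic volumes. The result follows from a sharp isocapacitary inequality for an invariant differential operator of order $2r$. No symmetrization is used. Instead we deform a minimizer by CR automorphisms of concentric spheres, and we determine the sign of the trace of its second variation.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about extremal problems in the integral geometry of complex space forms. In a real space form, the measures of the totally geodesic $r$-planes meeting a convex body are its quermassintegrals. In euclidean space they are minimized by balls when the volume is fixed. Gao, Hug and Schneider (cf. \cite{ghs}) raised the corresponding question in constant curvature, and answered it for hyperplanes by reflections. Recently Wei and Zhang (cf. \cite{wz}) have obtained all the inequalities between quermassintegrals of convex bodies in real hyperbolic space. Hyperplanes meeting an arbitrary measurable subset of real projective space are treated in \cite{igpbf}.

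In complex space forms, the role of the quermassintegrals is played by
\[
\phi_{n-r}(\Omega)=\int_{\LL}\chi(\Omega\cap L)\,dL ,
\]
where $\LL$ is the space of totally geodesic complex submanifolds of complex dimension $r$ (complex $r$-planes). Abardia, Gallego and Solanes (cf. \cite{ags}) expressed these valuations through hermitian intrinsic volumes, and the kinematic formulas were completed in \cite{bfs}. Much less is known about inequalities. In $\C^n$, some were found in \cite{aw}, and the isoperimetric problem for $\phi_{n-r}$ is posed in \cite{sw}. In complex hyperbolic space there are no totally geodesic real hypersurfaces, so the arguments based on reflections are not available. To our knowledge, no sharp lower bound for $\phi_{n-r}$ at given volume was known there.

Let $M$ be the complex hyperbolic space of complex dimension $n\geq2$ and holomorphic curvature $-4$. Put $k=n-r$. For a compact set $K\subset M$, let $\Phi_r(K)$ be the invariant measure of the set of complex $r$-planes meeting $K$. If $K$ is geodesically convex, this is $\phi_{n-r}(K)$. We write $|K|=\vol(K)/\omega_{2n}$, where $\omega_{2n}=\pi^n/n!$, so that a ball of radius $\rho$ has $|B|=\sinh^{2n}\rho$. The measure $dL$ can be normalized (cf. Lemma \ref{measure}) so that balls satisfy $\Phi_r(B)=I(|B|)$, where
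\[
I(v)=\int_0^{v^{1/n}}k\,t^{k-1}(1+t)^r\,dt=\sum_{j=0}^r\binom rj\frac{k}{k+j}\,v^{(k+j)/n}.
\]
The following is our main result.

\begin{thmA}
Let $1\le r\le n/2$. Every compact set $K\subset M$ satisfies
\begin{equation}\label{main}
\Phi_r(K)\ge I(|K|),
\end{equation}
with equality for geodesic balls. If $r<n/2$, $|K|>0$ and equality holds, then $K$ is the union of a geodesic ball and a set of volume zero.
\end{thmA}

No convexity or regularity is assumed, and the volume is arbitrary. The theorem covers the complex hyperbolic plane, where $r=1$ is the only case. We do not settle the range $r>n/2$, in which our method fails (cf. Remark \ref{limit}), nor the uniqueness in \eqref{main} for $r=n/2$.

Theorem A is deduced from a statement about the operator
\begin{equation}\label{defP}
P=c_{n,r}\prod_{j=1}^r\big(-\Delta-4j(n-j)\big),
\end{equation}
where $c_{n,r}>0$ is fixed in Lemma \ref{inversion}. Let $E(u)=\langle Pu,u\rangle$ be its quadratic form on the Sobolev space $H^r(M)$.

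\begin{thmB}
Let $1\le r\le n/2$, let $u\in H^r(M)$ be real valued, and put $K=\{u=1\}$. Then $E(u)\ge I(|K|)$. If $|K|>0$ and equality holds, then $K$ is a geodesic ball up to a set of volume zero.
\end{thmB}

For $r=1$, this inequality would also follow by rearrangement from the isoperimetric inequality between area and volume, which is the subject of the recent preprint \cite{kalaj}. We do not use that work. For $r\ge2$, rearrangement does not preserve $H^r$.

The proof goes as follows. The proportion $u(x)$ of planes through $x$ that meet $K$ equals $1$ on $K$, and its energy is at most $\Phi_r(K)$ (see Section \ref{planes}). Bounding projections by means of an energy is a classical device, cf. Mattila \cite{mattila}. Next we move all the spheres around a point by the same CR automorphism. We show that the second variations of $E$ along these motions have negative sum unless $u$ is radial (see Section \ref{variation}). This rests on a positivity property of $P$ on bigraded spherical harmonics, which is the main step (see Section \ref{bidegree}). Testing a centered minimizer with conformal vector fields is an idea found in \cite{hersch,ls,fl}. The centering is obtained here from a subcritical approximation, in the spirit of \cite{hw}.

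\section{Complex planes and energy}\label{planes}

Fix $o\in M$, and take polar coordinates $(\rho,\theta)\in(0,\infty)\times S^{2n-1}$ around it. We abbreviate $\sh=\sinh\rho$, $\ch=\cosh\rho$ and $t=\sh^2$. Let $T$ be the Hopf vector field $i\theta$ on the sphere, and call horizontal the vectors orthogonal to it. On the sphere of radius $\rho$, the round metric is multiplied by $\sh^2$ on horizontal vectors and by $\sh^2\ch^2$ on $T$. Thus
\begin{equation}\label{laplace}
\Delta=\partial_\rho^2+\Big((2n-1)\frac{\ch}{\sh}+\frac{\sh}{\ch}\Big)\partial_\rho+\frac{\Delta_{S^{2n-1}}}{\sh^2}-\frac{T^2}{\ch^2}.
\end{equation}
Integrals over $M$ refer to the normalized volume. For $L\in\LL$ we put $t(L)=\sinh^2d(o,L)$. The stabilizer $U(n)$ of $o$ is transitive on each level set of this function.

\begin{definition}
For a function $g$ on $\LL$, let $R^*g(x)$ be the mean value of $g$ over the planes through $x$. For $f\in C_c^\infty(M)$, let $Rf(L)$ be the integral of $f$ over $L$, normalized so that $\langle Rf,g\rangle=\langle f,R^*g\rangle$.
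\end{definition}

By Jensen's inequality, $R^*$ maps $L^2(\LL)$ continuously into $L^2_{loc}(M)$.

\begin{lemma}\label{measure}
If $g$ depends only on $t(L)$, then
\begin{equation}\label{beta}
t^{n-1}R^*g(t)=\frac1{B(k,r)}\int_0^tg(\sigma)\,\sigma^{k-1}(t-\sigma)^{r-1}d\sigma ,
\end{equation}
where $B(k,r)$ is the beta function. After normalizing $dL$, the function $t(L)$ has distribution $w(\sigma)d\sigma$, with $w(\sigma)=k\sigma^{k-1}(1+\sigma)^r$.
\end{lemma}

\begin{proof}
Represent points by vectors of square $-1$ in $\C^{n,1}$, and write $o=\ch\cdot x+\sh\cdot e$ with $e\perp x$ a unit vector. A plane $L$ through $x$ corresponds to $\C x\oplus V$ with $V\subset x^\perp$. Then $t(L)=t(x)z$, where $z$ is the squared norm of the component of $e$ orthogonal to $V$. For uniformly distributed $V$, the density of $z$ is $z^{k-1}(1-z)^{r-1}/B(k,r)$. This gives \eqref{beta}.

Hence, under the invariant measure on pairs $x\in L$, the density of $(t,\sigma)=(t(x),t(L))$ is proportional to $\sigma^{k-1}(t-\sigma)^{r-1}$. On the other hand, if $y$ is the point of $L$ closest to $o$, then $1+t=(1+\sigma)\cosh^2d(x,y)$. So the volume element of $L$ is distributed proportionally to $(t-\sigma)^{r-1}(1+\sigma)^{-r}dt$. The quotient of these two densities is a multiple of $w$.
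\end{proof}

The next lemma is an inversion formula of Helgason's type (cf. \cite{helgason}).

\begin{lemma}\label{inversion}
The operator $R^*R$ is convolution with a positive multiple of $t^{-k}$. For a suitable $c_{n,r}>0$ we have $PR^*Rf=R^*RPf=f$ for all $f\in C_c^\infty(M)$.
\end{lemma}

\begin{proof}
Up to a factor, $R^*Rf(o)$ is the integral of the spherical means of $f$ against $d(t^r)$, while the volume is $d(t^n)$. This proves the first claim. By \eqref{laplace},
\[
\big(-\Delta-4a(n-a)\big)t^{-a}=4a(n-1-a)\,t^{-a-1},\qquad 0<a<n-1,
\]
in the sense of distributions. For $a=n-1$ the left hand side is a positive multiple of the Dirac mass at $o$. Apply this for $a=k,\dots,n-1$, and recall that $\Delta$ commutes with convolution by radial functions.
\end{proof}

The spectrum of $-\Delta$ is $[n^2,\infty)$, and $4j(n-j)=n^2-(n-2j)^2$. So $E\ge0$, and $E(u)+\delta\|u\|_{L^2}^2$ is equivalent to $\|u\|_{H^r}^2$ for every $\delta>0$. If $2r<n$ this also holds for $\delta=0$. By Lemma \ref{inversion}, $U=RP$ extends to a bounded operator $H^r(M)\to L^2(\LL)$ with
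\begin{equation}\label{isometry}
\|Uu\|^2=E(u),\qquad R^*Uu=u .
\end{equation}

\begin{proposition}\label{crofton}
Let $2r\le n$ and let $K$ be compact. There are $u_j\in H^r(M)$ with $u_j=1$ almost everywhere on $K$ and $\limsup E(u_j)\le\Phi_r(K)$. If $2r<n$, one can take $u_j$ independent of $j$.
\end{proposition}

\begin{proof}
Let $\mathcal G$ be the closure of $U(C_c^\infty(M))$. First we check that $Rf\in\mathcal G$ for $f\in C_c^\infty(M)$. The function $h=R^*Rf$ satisfies $Ph=f$, and it is $O(e^{-2k\rho})$ together with all its covariant derivatives. Let $\chi_j=\chi(\rho/j)$, where $\chi$ is smooth, equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. For large $j$,
\[
\|U(\chi_jh)-Rf\|^2=E(\chi_jh)-\langle\chi_j^2h,Ph\rangle=\tfrac12\big\langle[\chi_j,[P,\chi_j]]h,h\big\rangle .
\]
The coefficients of the double commutator are $O(j^{-2})$, and they are supported in $j\le\rho\le2j$. The volume density is $O(e^{2n\rho})$ and $4k\ge2n$. So this expression is $O(1/j)$.

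Now let $g$ be the indicator function of the set of planes meeting $K$. Then $\|g\|^2=\Phi_r(K)$, and $u=R^*g$ equals $1$ on $K$. Let $g_0$ be the orthogonal projection of $g$ on $\mathcal G$. By the previous paragraph $R^*g_0=u$. Choose $h_j\in C_c^\infty(M)$ with $Uh_j\to g_0$. Then $E(h_j)\to\|g_0\|^2\le\Phi_r(K)$, and $h_j\to u$ in $L^2_{loc}$. If $2r<n$, the convergence takes place in $H^r$, and we take $u_j=u$.

In general, $\langle h_j-u,P\psi\rangle=\langle Uh_j-g_0,U\psi\rangle$ for $\psi\in C_c^\infty(M)$. So $Ph_j\to Pu$ in $H^{-r}$, and $h_j\to u$ in $H^r_{loc}$ by interior elliptic estimates. We take $u_j=h_j+\zeta(u-h_j)$, where $\zeta\in C_c^\infty(M)$ equals $1$ on $K$.
\end{proof}

\begin{lemma}\label{radial}
Theorem B holds when $u$ depends only on $\rho$.
\end{lemma}

\begin{proof}
The function $g=Uu$ depends only on $t(L)$, and $E(u)=\int g^2w$. We may assume $|K|>0$. Let $Z\subset(0,\infty)$ be the set of values of $t$ where $u=1$, so that $|K|=\int_Zn\sigma^{n-1}d\sigma$. By \eqref{beta} and \eqref{isometry},
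\[
\int_0^t(g(\sigma)-1)\,\sigma^{k-1}(t-\sigma)^{r-1}d\sigma=0\qquad\text{for }t\in Z .
\]
The derivatives of orders $1,\dots,r$ of the left hand side also vanish almost everywhere on $Z$. Hence, for almost every $t\in Z$, we have $g(t)=1$ and
\begin{equation}\label{moments}
\int_0^t(g(\sigma)-1)\,\sigma^{k-1+j}d\sigma=0,\qquad j=0,\dots,r-1 .
\end{equation}
Write $w=w_0+k\sigma^{n-1}$. Then $w_0$ is a positive combination of the powers in \eqref{moments}. Using $g^2\ge2g-1$, we get for such $t$
\[
E(u)\ge\int_0^tg^2w_0+\int_Zk\sigma^{n-1}d\sigma\ge\int_0^tw_0+\frac kn|K| .
\]
Let $t$ tend to the essential supremum of $Z$. This is at least $|K|^{1/n}$, with equality only if $K$ is a ball up to a null set. The result follows.
\end{proof}

\section{The energy on spherical harmonics}\label{bidegree}

Let $\mathcal H_{p,q}$ be the space of spherical harmonics of bidegree $(p,q)$ on $S^{2n-1}$. These spaces are irreducible and pairwise inequivalent under $U(n)$, and they span $L^2(S^{2n-1})$ (cf. \cite[Chapter 12]{rudin}).

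\begin{definition}
For real $\alpha,\beta,\nu$ and an integer $r\geq0$, consider the operators on $C_c^\infty(0,\infty)$
\begin{align*}
D_{\alpha,\beta}&=-\partial_\rho^2+\frac{\alpha^2-1/4}{\sh^2}-\frac{\beta^2-1/4}{\ch^2},\\
A_r^\nu(\alpha,\beta)&=\prod_{i=0}^{r-1}\big(D_{\alpha,\beta}+(\nu-r+1+2i)^2\big).
\end{align*}
We put $A_{-1}^\nu=0$ and $A_r^\nu[a,b]=A_r^\nu(a+b,a-b)$. An operator $C$ is called nonnegative if $\int\bar f\,Cf\,d\rho\ge0$ for all $f\in C_c^\infty(0,\infty)$.
\end{definition}

Note that $A_r^\nu(\alpha,\beta)$ is even in each of $\alpha,\beta,\nu$. In particular $A_r^\nu[a,b]=A_r^\nu[b,a]$.

Write functions on $M\setminus\{o\}$ as $\sh^{1/2-n}\ch^{-1/2}f(\rho)Y(\theta)$ with $Y\in\mathcal H_{p,q}$. By \eqref{laplace}, $-\Delta-n^2$ acts on $f$ as $D_{p+q+n-1,\,p-q}$. So $P$ acts on $f$ as $c_{n,r}A_{p,q}$, where
\begin{equation}\label{Apq}
A_{p,q}=A_r^{n-r-1}\Big[p+\frac{n-1}2,\ q+\frac{n-1}2\Big].
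\end{equation}
We need to understand how this operator depends on $p$.

\subsection{A recurrence}
The following relation is of the same kind as the commutator identities for conformally covariant operators used in \cite{case}. Functions of $\rho$ are regarded as multiplication operators.

\begin{lemma}\label{contiguous}
For $r\geq 0$,
\begin{multline}\label{cont}
\ch\,A_r^\nu(\alpha,\beta+1)\ch-\sh\,A_r^\nu(\alpha+1,\beta)\sh\\
=A_r^{\nu+1}(\alpha,\beta)-2r(\alpha+\beta+\nu+r+1)A_{r-1}^\nu(\alpha,\beta).
\end{multline}
\end{lemma}

\begin{proof}
Let $e_{\lambda,\mu}=\sh^{\lambda+1/2}\ch^{\mu+1/2}$. A direct computation gives
\[
\big(D_{\alpha,\beta}+(\lambda+\mu+1)^2\big)e_{\lambda,\mu}=(\alpha^2-\lambda^2)e_{\lambda-2,\mu}-(\beta^2-\mu^2)e_{\lambda,\mu-2}.
\]
Put $h_i(\alpha,\lambda)=\prod_{l=0}^{i-1}(\alpha^2-(\lambda-2l)^2)$. Applying the factors of $A_r^\nu$ in their order, we find that if $\lambda+\mu=r-2-\nu$, then
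\begin{equation}\label{binomial}
A_r^\nu(\alpha,\beta)e_{\lambda,\mu}=\sum_{i+j=r}\binom ri(-1)^jh_i(\alpha,\lambda)h_j(\beta,\mu)\,e_{\lambda-2i,\mu-2j}.
\end{equation}
It suffices to test \eqref{cont} on the functions $e_{\lambda,\mu}$ with $\lambda+\mu=r-3-\nu$, since they span a space of infinite dimension. For these, \eqref{binomial} applies to all four terms of \eqref{cont}.

Multiply $A_r^{\nu+1}e_{\lambda,\mu}$ by $1=\ch^2-\sh^2$, subtract it from the left hand side, and use
\[
h_i(\alpha+1,\lambda+1)-h_i(\alpha,\lambda)=2i(\alpha-\lambda+2i-2)\,h_{i-1}(\alpha,\lambda).
\]
The outcome is
\[
-2r\!\!\sum_{i+j=r-1}\!\!\binom{r-1}i(-1)^j(\alpha-\lambda+2i+\beta-\mu+2j)\,h_i(\alpha,\lambda)h_j(\beta,\mu)\,e_{\lambda-2i,\mu-2j}.
\]
The factor $\alpha-\lambda+2i+\beta-\mu+2j$ equals $\alpha+\beta+\nu+r+1$.
\end{proof}

\begin{lemma}\label{difference}
For $r\ge1$,
\begin{equation}\label{diff}
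\frac{A_r^\nu[a+1,b]-A_r^\nu[a-1,b]}{4r}=(a+b)\frac1{\sh\ch}\,Z\,\frac1{\sh\ch}+\frac1{\ch}\,W\frac1{\ch},
\end{equation}
where
\begin{align*}
Z&=A_{r-1}^{\nu-1}[a,b]+2(r-1)(\nu-r+1)A_{r-2}^\nu[a,b],\\
W&=(b+\tfrac12)A_{r-1}^\nu[a-\tfrac12,b-\tfrac12]+(b-\tfrac12)A_{r-1}^\nu[a+\tfrac12,b+\tfrac12].
\end{align*}
\end{lemma}

\begin{proof}
Changing the sign of $\alpha$, or of $\beta$, in \eqref{cont} and subtracting gives
\begin{align}
A_r^\nu(\alpha+1,\beta)-A_r^\nu(\alpha-1,\beta)&=4r\alpha\sh^{-1}A_{r-1}^\nu(\alpha,\beta)\sh^{-1},\label{da}\\
A_r^\nu(\alpha,\beta+1)-A_r^\nu(\alpha,\beta-1)&=-4r\beta\ch^{-1}A_{r-1}^\nu(\alpha,\beta)\ch^{-1}.\notag
\end{align}
Take $\alpha=a+b$ and $\beta=a-b$. Let $X$ be the mean of the two operators $A_{r-1}^\nu(\alpha,\beta\pm1)$, and $Y$ the mean of $A_{r-1}^\nu(\alpha\pm1,\beta)$. We go from $(\alpha-1,\beta-1)$ to $(\alpha+1,\beta+1)$ in the two possible orders, and average. This shows that the left hand side of \eqref{diff} is
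\[
\alpha\sh^{-1}X\sh^{-1}-\beta\ch^{-1}Y\ch^{-1}
=\frac{\alpha}{\sh\ch}\big(\ch X\ch-\sh Y\sh\big)\frac1{\sh\ch}+\frac{2b}{\ch}\,Y\frac1{\ch}.
\]
Next use \eqref{cont} with $r-1$ and $-\nu$ in place of $r$ and $\nu$. Averaging over $\pm(\alpha,\beta)$, we get
\[
\ch X\ch-\sh Y\sh=Z-2(r-1)A_{r-2}^\nu[a,b].
\]
Finally $2bY-2(r-1)\alpha\sh^{-1}A_{r-2}^\nu[a,b]\sh^{-1}=W$, by \eqref{da} with $r-1$ in place of $r$.
\end{proof}

\subsection{Positivity}
We denote $(x)_d=x(x+1)\cdots(x+d-1)$.

\begin{proposition}\label{positivity}
Let $r\ge0$ and $\nu\ge r-1$. Put $\gamma=r-\frac12$, $x=a-\gamma$ and $y=b-\gamma$. Then
\[
A_r^\nu[a,b]=\sum_{d,e\ge0}(x)_d\,y^e\,C_{d,e}
\]
with nonnegative operators $C_{d,e}$.
\end{proposition}

\begin{proof}
We use induction on $r$, the case $r=0$ being trivial. Let $\K$ be the cone of polynomials in $x,y$ of the stated form. Let $S$ be the shift $x\mapsto x+1$, and $\nabla=1-S^{-1}$. Since $\nabla(x)_d=d(x)_{d-1}$, every power series in $\nabla$ with nonnegative coefficients preserves $\K$. This applies to $S^\varepsilon=(1-\nabla)^{-\varepsilon}$ for $\varepsilon\ge0$. The cone is also preserved by the shifts $y\mapsto y+\varepsilon$, by multiplication by $y$ or $b$, and by $C\mapsto\psi C\psi$ for a real function $\psi(\rho)$.

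We claim that the right hand side of \eqref{diff} belongs to $\K^*=(1+S)\K$. Note first that
\begin{equation}\label{SK}
S\K\subset\K^*,
\end{equation}
because $S/(1+S)=1/(2-\nabla)$.

The induction hypothesis applies to both terms of $Z$, and $\nu-r+1\ge0$. Hence $Z\in S\K$, and $bZ\in\K^*$ by \eqref{SK}. The degree of $Z$ in $x$ is at most $2r-2$, and
\[
2a\,(x+1)_d=(1+S)(x)_{d+1}+(2r-2-d)(x+1)_d .
\]
So $aZ\in\K^*$ as well.

We turn to $W$. If $r=1$, then $W=2b\in\K^*$. Let $r\ge2$, and write $A_{r-1}^\nu[a,b]=Q(x+1,y+1)$ with $Q\in\K$. Both $Q_0=Q(x,y+\frac12)$ and $Q_1=Q(x,y+\frac32)-Q_0$ belong to $\K$, and
\[
W=(b-\tfrac12)S^{3/2}Q_1+(b-\tfrac32)(1+S)S^{1/2}Q_0+(2+S)S^{1/2}Q_0 .
\]
Since $b-\frac32=y+r-2$, the first two terms are in $\K^*$. For the third one, we have
\[
\frac{(2+S)S^{1/2}}{1+S}=\frac{3-2\nabla}{(2-\nabla)\sqrt{1-\nabla}}
=\frac32\exp\sum_{l\ge1}\Big(\frac12+\frac1{2^l}-\frac{2^l}{3^l}\Big)\frac{\nabla^l}l ,
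\]
and all the coefficients in the exponent are positive. This proves the claim.

Now $S-S^{-1}=(1+S)\nabla$, and $1+S$ is injective on polynomials. Therefore $\nabla A_r^\nu\in\K$, which means that
\[
A_r^\nu[a,b]=A_r^\nu[\gamma,b]+\sum_{d\ge1,\,e\ge0}(x)_d\,y^e\,C_{d,e},\qquad C_{d,e}\ge0 .
\]
To deal with the first term, put $b=\gamma$ in this formula and use the symmetry in $a,b$. We get
\[
A_r^\nu[\gamma,b]=A_r^\nu[\gamma,\gamma]+\sum_{d\ge1}(y)_d\,C_{d,0}.
\]
The polynomials $(y)_d$ have nonnegative coefficients. Moreover $A_r^\nu[\gamma,\gamma]$ is a polynomial with nonnegative coefficients in the nonnegative operator $D_{2r-1,0}$, so it is nonnegative.
\end{proof}

\begin{corollary}\label{super}
Let $1\le r\le n/2$. For $p\ge1$ and $q\ge0$, the operator
\[
G_{p,q}=p\,A_{p+1,q}+(p+n-1)A_{p-1,q}-(2p+n-1)A_{p,q}
\]
satisfies $G_{p,q}\le-(\sh\ch)^{-2r}$.
\end{corollary}

\begin{proof}
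In \eqref{Apq} we have $\nu=n-r-1\ge r-1$ and $\frac{n-1}2\ge\gamma$. By Proposition \ref{positivity} and a nonnegative shift in $x$, for fixed $q$ we can write
\[
A_{p,q}=\sum_{d=0}^{2r}(p)_d\,C_d,\qquad C_d\ge0 .
\]
Since
\[
p\,(p+1)_d+(p+n-1)(p-1)_d-(2p+n-1)(p)_d=-d(n-d)(p)_{d-1},
\]
it follows that
\begin{equation}\label{G}
G_{p,q}=-\sum_{d=1}^{2r}d(n-d)(p)_{d-1}C_d .
\end{equation}
Every term of the sum is nonnegative, because $2r\le n$. The part of $D_{a+b,a-b}$ that depends on $a$ is $(a^2+2ab\cosh2\rho)(\sh\ch)^{-2}$. Comparing the two leading coefficients in $a$, we find
\[
C_{2r-1}=r\,(2b\cosh2\rho+n-2r)(\sh\ch)^{-2r},\qquad b=q+\tfrac{n-1}2 .
\]
The term $d=2r-1$ of \eqref{G} gives the stated bound.
\end{proof}

\section{Variation formulas}\label{variation}

For $\xi\in\C^n$, consider the vector field
\[
X_\xi(\theta)=\xi-\Big(\sum_l\theta_l\bar\xi_l\Big)\theta
\]
on $S^{2n-1}$. Its flow $\gamma_\tau^\xi$ consists of boundary values of holomorphic automorphisms of the unit ball. So it preserves the horizontal distribution. We define diffeomorphisms of $M\setminus\{o\}$ by
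\[
F_\tau^\xi(\rho,\theta)=(\rho,\gamma_\tau^\xi\theta).
\]
Sums over $\xi$ will run over an orthonormal basis of $\C^n$ as a real vector space.

\subsection{Variation of the volume}
We have $\diver X_\xi=-2n\re\sum_l\theta_l\bar\xi_l$. Hence $\sum_\xi(\diver X_\xi)X_\xi=-2nX_\theta(\theta)=0$, and so
\begin{equation}\label{symmetric}
\sum_\xi X_\xi^2=-\sum_\xi X_\xi^*X_\xi\qquad\text{on }L^2(S^{2n-1}).
\end{equation}
This operator is symmetric and annihilates the constants. Changing variables on each sphere, we obtain the following.

\begin{lemma}\label{volume}
Let $f\in L^1(M)$, and put $V_\xi(\tau)=\int_Mf\circ F_\tau^\xi$. Then $\sum_\xi V_\xi''(0)=0$. If $\int_Mf\,\theta=0$, then $V_\xi'(0)=0$ for every $\xi$.\qed
\end{lemma}

\subsection{Variation of the energy}
The maps $F_\tau^\xi$ are not smooth at $o$, so we first check that they act on $H^r(M)$.

\begin{lemma}\label{bounded}
Composition with $F_\tau^\xi$ preserves $H^r(M)$, and $u\mapsto E(u\circ F_\tau^\xi)$ is a smooth family of bounded quadratic forms on this space.
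\end{lemma}

\begin{proof}
Let $\mathcal S$ be the algebra generated by $C^\infty(S^{2n-1})$, $\tanh\rho$ and $\ch^{-1}$. Let $\mathcal V$ be the $\mathcal S$-module spanned by the operators
\[
\coth\rho,\qquad\partial_\rho,\qquad(\sh\ch)^{-1}T,\qquad\sh^{-1}Y,
\]
where $Y$ ranges over the smooth horizontal fields on the sphere. This module contains $1$ and is closed under formal adjoints, and $\Delta$ is a sum of products of two of its elements. So $E(u)$ is a finite sum of terms $\langle Du,D'u\rangle$, where $D$ and $D'$ are products of $r$ elements of $\mathcal V$.

Commutators of elements of $\mathcal V$ lie in $\coth\rho\cdot\mathcal V$. By the Koszul formula, the $j$-th covariant derivative of any vector field in $\mathcal V$ is $O(\coth^j\rho)$. Thus $|Du|\le C\sum_{j\le r}\coth^{r-j}\rho\,|\nabla^ju|$, where $\nabla$ is now the Levi-Civita connection. Since $r<n$, the space $C_c^\infty(M\setminus\{o\})$ is dense in $H^r(M)$, and Hardy's inequality gives $\|Du\|_{L^2}\le C\|u\|_{H^r}$.

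The flow $\gamma_\tau^\xi$ takes horizontal fields to horizontal fields, and $T$ to a field $hT+Y$. Note that $(\sh\ch)^{-1}Y=\ch^{-1}\sh^{-1}Y$. Hence conjugation by $F_\tau^\xi$ preserves $\mathcal V$, with coefficients that are smooth functions of $(\tau,\theta)$. The Jacobian is also a smooth function of $(\tau,\theta)$. So $E(u\circ F_\tau^\xi)$ and its derivatives in $\tau$ are again sums of terms $\langle Du,D'u\rangle$, with bounds that are locally uniform in $\tau$. The same is true of $\|u\circ F_\tau^\xi\|_{L^2}^2$, and the statement follows by density.
\end{proof}

\begin{proposition}\label{energy}
Let $1\le r\le n/2$ and $u\in H^r(M)$. Then
\[
N(u):=\sum_\xi\left.\frac{d^2}{d\tau^2}\right|_{\tau=0}E(u\circ F_\tau^\xi)\le0 ,
\]
and equality holds only if $u$ depends only on $\rho$.
\end{proposition}

\begin{proof}
Extend $E$ to a hermitian form. For $u\in C_c^\infty(M\setminus\{o\})$,
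\[
N(u)=2\sum_\xi\big(E(X_\xi u)+\re\langle X_\xi^2u,Pu\rangle\big).
\]
This form is invariant under $U(n)$. By Schur's lemma, it is diagonal when $u$ is expanded in orthonormal bases of the spaces $\mathcal H_{p,q}$. So we compute it for $u=\sh^{1/2-n}\ch^{-1/2}f(\rho)Y(\theta)$, with $Y\in\mathcal H_{p,q}$ of unit norm, regarded as a harmonic polynomial in $z,\bar z$.

As a derivation, $X_\xi=\sum_l(\xi_lZ_l+\bar\xi_l\bar Z_l)$, where $Z_l=\partial_l-\bar z_l\sum_j\bar z_j\bar\partial_j$. Hence, for any hermitian form $H$,
\[
\sum_\xi H(X_\xi Y)=2\sum_l\big(H(Z_lY)+H(\bar Z_lY)\big).
\]
Put $m=p+q+n-1$. On the sphere, $\bar z_lY=Y_l+\partial_lY/m$ with $Y_l\in\mathcal H_{p,q+1}$. Therefore
\[
Z_lY=\frac{p+n-1}m\,\partial_lY-qY_l .
\]
From $\sum_l\langle\bar z_lY,\partial_lY\rangle=p$ we get $\sum_l\|\partial_lY\|^2=pm$, and then $\sum_l\|Y_l\|^2=(q+n-1)/m$. Thus the components of the $Z_lY$ in $\mathcal H_{p-1,q}$ and in $\mathcal H_{p,q+1}$ have total squared norms
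\[
\frac{p(p+n-1)^2}m\qquad\text{and}\qquad\frac{q^2(q+n-1)}m .
\]
For the $\bar Z_lY$ the roles of $p$ and $q$ are exchanged. By \eqref{symmetric}, the eigenvalue of $-\sum_\xi X_\xi^2$ on $\mathcal H_{p,q}$ is twice the sum of these four numbers. Using $A_{p,q}=A_{q,p}$, we conclude that $N(u)$ is a positive multiple of
\[
\frac1m\int_0^\infty\bar f\,\big(p(p+n-1)G_{p,q}+q(q+n-1)G_{q,p}\big)f\,d\rho ,
\]
where a term with vanishing coefficient is omitted.

Let $u_{p,q}$ denote the component of a general $u$ of bidegree $(p,q)$. By Corollary \ref{super}, there is $c>0$ such that
\[
N(u)\le-c\sum_{(p,q)\ne(0,0)}\int_M\frac{|u_{p,q}|^2}{(\sh\ch)^{2r}} .
\]
This extends to $H^r(M)$ by Lemma \ref{bounded}, density and Fatou's lemma.
\end{proof}

\section{Isoperimetric inequalities}\label{final}

\begin{proof}[Proof of Theorem B]
For $\delta,\eta>0$ and real valued $u\in H^r(M)$, consider
\[
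\mathcal F(u)=E(u)+\delta\|u\|_{L^2}^2-I(v_\eta(u)),\qquad v_\eta(u)=\int_{\{u=1\}}e^{-\eta\rho}.
\]
We will show that $\mathcal F\ge0$. The inequality then follows by letting $\delta,\eta\to0$.

First we see that $\mathcal F$ attains its infimum. The part of $\{u=1\}$ outside the ball $B_\ell$ of radius $\ell$ around $o$ contributes at most $e^{-\eta\ell}\|u\|_{L^2}^2$ to $v_\eta(u)$. Since $I(v)\le C(1+v)$, taking $\ell$ large shows that $\mathcal F$ is coercive on $H^r(M)$. A minimizing sequence $u_j$ has a subsequence converging to some $u$, weakly and almost everywhere. At almost every point where $u\neq1$ we have $u_j\ne1$ for large $j$. With the bound outside $B_\ell$, this gives $\limsup v_\eta(u_j)\le v_\eta(u)$. So $u$ is a minimizer.

Suppose that $\mathcal F(u)<0$. Then $K=\{u=1\}$ has positive volume. The first two terms of $\mathcal F$ are invariant under isometries, and $I$ is strictly increasing. Hence the function $x'\mapsto\int_Ke^{-\eta d(x',x)}dx$ has a maximum at $o$. It is differentiable by dominated convergence, so
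\begin{equation}\label{center}
\int_Ke^{-\eta\rho}\,\theta=0 .
\end{equation}
Now compare $u$ with the functions $u\circ F_\tau^\xi$, which belong to $H^r(M)$ by Lemma \ref{bounded}. We apply Lemma \ref{volume} to $u^2$ and to $e^{-\eta\rho}1_K$, recalling that $F_\tau^\xi$ preserves $\rho$. By \eqref{center}, the first variations of $v_\eta$ vanish. The sums of the second variations of $v_\eta$ and of $\|u\|_{L^2}^2$ vanish too. Therefore
\[
0\le\sum_\xi\left.\frac{d^2}{d\tau^2}\right|_{\tau=0}\mathcal F(u\circ F_\tau^\xi)=N(u).
\]
By Proposition \ref{energy}, $u$ depends only on $\rho$. Then Lemma \ref{radial} gives $E(u)\ge I(|K|)\ge I(v_\eta(u))$, which is a contradiction.

Assume now that $E(u)=I(|K|)$ with $|K|>0$. Then $u$ minimizes $\mathcal F$ for $\delta=\eta=0$, for any choice of the origin. Fix $x_0\in M$. Since $|K|<\infty$, the function
\[
x'\mapsto\int_K\big(d(x',x)-d(x_0,x)\big)dx
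\]
is finite and differentiable, and it tends to $+\infty$ at infinity. Take $o$ to be a point where it is minimal. Then \eqref{center} holds with $\eta=0$. As before, $u$ depends only on $\rho$, and $K$ is a ball up to a null set by Lemma \ref{radial}.
\end{proof}

\begin{proof}[Proof of Theorem A]
Take $u_j$ as in Proposition \ref{crofton}. By Theorem B,
\[
I(|K|)\le I(|\{u_j=1\}|)\le E(u_j),
\]
and \eqref{main} follows. Balls give equality by Lemma \ref{measure}.

If $2r<n$, we can take $u_j=u$ for all $j$. Equality in \eqref{main} then forces $|K|=|\{u=1\}|$ and equality in Theorem B. So $K$ differs from a ball by a null set. Being closed, it contains that ball.
\end{proof}

The Crofton formula of \cite{ags} turns Theorem A into inequalities between the hermitian intrinsic volumes $\mu_{2j,q}$ defined there.

\begin{corollary}\label{hermitian}
Let $1\le r\le n/2$. Among compact geodesically convex domains in $M$ with smooth boundary and given volume, the valuation
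\[
\sum_{j=k}^n(-1)^{j-k}\frac{\omega_{2n-2j}}{\binom nj}\Bigg((j-k+1)\mu_{2j,j}+\sum_{q=\max\{0,2j-n\}}^{j-1}\frac1{4^{j-q}}\binom{2j-2q}{j-q}\mu_{2j,q}\Bigg)
\]
is minimized by geodesic balls, and only by them if $r<n/2$. Here $\omega_i$ is the volume of the unit ball of $\mathbb R^i$. In particular, every such domain $\Omega$ satisfies
\[
\int_{\partial\Omega}\big(\operatorname{tr}\II+\II(J\mathbf n,J\mathbf n)\big)\ge4n^2\omega_{2n}^{1/n}\,\vol(\Omega)^{1-1/n}+4n(n+1)\vol(\Omega),
\]
where $\mathbf n$ is the unit normal, $J$ is the complex structure, $\II\geq0$ is the second fundamental form, and the integral is taken with respect to riemannian area.
\end{corollary}

\begin{proof}
By the main theorem of \cite{ags}, the displayed valuation is a positive multiple of $\phi_{n-r}$, and so of $\Phi_r$ on convex domains. For $r=1$ it equals
\[
\frac1{4n}\int_{\partial\Omega}\big(\operatorname{tr}\II+\II(J\mathbf n,J\mathbf n)\big)-2\vol(\Omega).
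\]
On a ball $B$, the principal curvatures are $\coth\rho$, with multiplicity $2n-2$, and $2\coth2\rho$ in the direction $J\mathbf n$. So its value there is $n\omega_{2n}I(|B|)$.
\end{proof}

\begin{remark}\label{limit}
The hypothesis $2r\le n$ cannot be removed from Proposition \ref{energy}. Indeed, identity \eqref{G} holds for every $r$, with $C_{2r}=(\sh\ch)^{-2r}$. If $2r>n$, its leading term in $p$ is positive. So $N$ is positive on suitable functions that oscillate rapidly along the Hopf circles. Balls still give equality in \eqref{main} for these values of $r$. We do not know whether the inequality holds.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ags} J.~Abardia, E.~Gallego, G.~Solanes, \emph{The Gauss-Bonnet theorem and Crofton-type formulas in complex space forms}, Israel J. Math. 187 (2012), 287--315.

\bibitem{aw} J.~Abardia, T.~Wannerer, \emph{Aleksandrov-Fenchel inequalities for unitary valuations of degree 2 and 3}, Calc. Var. Partial Differential Equations 54 (2015), 1767--1791.

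\bibitem{bfs} A.~Bernig, J.~H.~G.~Fu, G.~Solanes, \emph{Integral geometry of complex space forms}, Geom. Funct. Anal. 24 (2014), 403--492.

\bibitem{case} J.~S.~Case, \emph{The Frank-Lieb approach to sharp Sobolev inequalities}, Commun. Contemp. Math. 23 (2021).

\bibitem{fl} R.~L.~Frank, E.~H.~Lieb, \emph{Sharp constants in several inequalities on the Heisenberg group}, Ann. of Math. 176 (2012), 349--381.

\bibitem{ghs} F.~Gao, D.~Hug, R.~Schneider, \emph{Intrinsic volumes and polar sets in spherical space}, Math. Notae 41 (2003), 159--176.

\bibitem{hw} F.~Hang, X.~Wang, \emph{A simpler proof of Frank and Lieb's sharp inequality on the Heisenberg group}, preprint, 2022.

\bibitem{helgason} S.~Helgason, \emph{Integral geometry and Radon transforms}, Springer, New York, 2011.

\bibitem{hersch} J.~Hersch, \emph{Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes}, C. R. Acad. Sci. Paris 270 (1970), 1645--1648.

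\bibitem{igpbf} A.~Ibiapina, C.~Gomes, A.~Pio, S.~Belo, E.~Ferreira, \emph{An orthogonality inequality in $\mathbb{RP}^{n-1}$ and the double-cap conjecture}, arXiv:2610.27523.

\bibitem{kalaj} D.~Kalaj, \emph{The Gromov--Ros conjecture for rank-one symmetric spaces of noncompact type}, arXiv:2607.20055.

\bibitem{ls} H.~B.~Lawson, J.~Simons, \emph{On stable currents and their application to global problems in real and complex geometry}, Ann. of Math. 98 (1973), 427--450.

\bibitem{mattila} P.~Mattila, \emph{Orthogonal projections, Riesz capacities, and Minkowski content}, Indiana Univ. Math. J. 39 (1990), 185--198.

\bibitem{rudin} W.~Rudin, \emph{Function theory in the unit ball of $\C^n$}, Springer, New York, 1980.

\bibitem{sw} C.~Saroglou, T.~Wannerer, \emph{Complex and quaternionic analogues of Busemann's random simplex and intersection inequalities}, arXiv:2409.01057.

\bibitem{wz} Y.~Wei, X.~Zhang, \emph{Alexandrov--Fenchel inequalities for convex bodies in hyperbolic space}, arXiv:2611.41083.

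\end{thebibliography}

\end{document}
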